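\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\at}[1]{\langle #1\rangle}
\newcommand{\claim}[2]{\par\medskip\noindent(#1)\quad{\sl #2}\par\medskip}

\begin{document}

\begin{center}
{\bf FULLY DYNAMIC MINOR TESTING IN SUBPOLYNOMIAL TIME}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf ABSTRACT}
\medskip
We prove that membership in any fixed minor-closed class can be maintained deterministically, under insertions and deletions of edges in an $n$-vertex graph, in amortized time $2^{O(\sqrt{\log n})}$ per update. Subpolynomial bounds were known for planarity and for classes of bounded tree-width. If the changing graph excludes a fixed minor, then within the same time we can decide the $k$ disjoint paths problem for terminals named at the time of the query. The main step is the following. Let $P$ be a graph with no $K_t$ minor whose vertices are declared to be terminals one at a time. Then one can maintain a graph that behaves like $P$ with respect to all small rooted topological minors, whatever is attached to the terminals, while changing on average a bounded number of edges per terminal. The proof applies the Flat Wall Theorem, with the linear bound of Kawarabayashi, Thomas and Wollan, to the neighborhoods of a system of disjoint trees.

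\section{Introduction}

Graphs are finite and simple throughout, and logarithms are to the base two. Robertson and Seymour proved that every minor-closed class of graphs is described by finitely many excluded minors~\cite{RS20}, and that each of them can be tested for in cubic time~\cite{RS13}. Korhonen, Pilipczuk and Stamoulis~\cite{KPS} reduced the time to $n^{1+o(1)}$. These algorithms examine one fixed graph. We are interested in a graph that keeps changing, and we want to know the answer after every change without reading the graph again.

\subsection{Dynamic Minor Testing}

An \emph{update} is the insertion or deletion of an edge. The class that has received most attention is that of planar graphs. Galil, Italiano and Sarnak~\cite{GIS} maintained planarity in time $O(n^{2/3})$ per update, and Eppstein, Galil, Italiano and Spencer~\cite{EGIS} in amortized time $O(n^{1/2})$. The latter bound stood for more than twenty years, until Holm and Rotenberg~\cite{HR} proved the following.

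\begin{Theorem}\label{thm:hr}
Planarity can be maintained in amortized time $O(\log^3n)$ per update.
\end{Theorem}

The other well understood case is that of classes of bounded tree-width, that is, classes that exclude a planar graph. Here Korhonen, Majewski, Nadara, Pilipczuk and Soko\l owski~\cite{KMNPS} obtained amortized update time $n^{o(1)}$, and Korhonen~\cite{Kor} improved this as follows.

\begin{Theorem}\label{thm:kor}
For every planar graph $H$, the presence of an $H$ minor can be maintained in amortized time $O(\log n)$ per update.
\end{Theorem}

The first of these results maintains a planar drawing, and the second a tree-decomposition of bounded width. Neither is available for a general minor-closed class, and we know of no earlier sublinear bound in that generality, or even for the class of linklessly embeddable graphs. Our main result gives a subpolynomial bound for all minor-closed classes.

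\begin{Theorem}\label{thm:main}
For every minor-closed class $\mathcal C$ there are a constant $c$ and a deterministic algorithm that performs the following task.\\
{\bf Input:} An integer $n$, followed by a sequence of updates, presented one at a time, of the initially edgeless graph on $n$ vertices.\\
{\bf Output:} After each update, whether the current graph belongs to $\mathcal C$.\\
{\bf Running time:} $O\big((n+q)2^{c\sqrt{\log n}}\big)$ for the first $q$ updates.
\end{Theorem}

No assumption is made about the changing graph. In the special cases covered by Theorems~\ref{thm:hr} and~\ref{thm:kor} those theorems remain faster, and we do not know whether polylogarithmic time is possible for every class.

\subsection{Disjoint Paths Queries}

We deduce Theorem~\ref{thm:main} from a result about rooted subdivisions.

\begin{Definition}
A \emph{$\delta$-query} is a pair $(\Pi,\varphi)$, where $\Pi$ is a graph with at most $\delta$ edges and no isolated vertices, and $\varphi$ is an injection defined on a subset of $V(\Pi)$. The values of $\varphi$ are the \emph{roots}. A graph \emph{realizes} the query if it contains a subdivision of $\Pi$ in which $\varphi(u)$ is the branch vertex corresponding to $u$, whenever $\varphi(u)$ is defined.
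\end{Definition}

If $\Pi$ is a matching of size $k$ and $\varphi$ is defined everywhere, this is the $k$ disjoint paths problem.

\begin{Theorem}\label{thm:query}
For all integers $t,\delta\ge2$ there are a constant $c$ and a deterministic algorithm that performs the following task.\\
{\bf Input:} An integer $n$, followed by a sequence of updates and $\delta$-queries, presented one at a time, for the initially edgeless graph on $n$ vertices. The graph never has a $K_t$ minor.\\
{\bf Output:} For each query, whether the current graph realizes it.\\
{\bf Running time:} $O\big((n+q)2^{c\sqrt{\log n}}\big)$ for the first $q$ operations.
\end{Theorem}

\subsection{Flat Walls and Small Equivalent Graphs}

Baste, Sau and Thilikos~\cite{BST} proved that a graph with no $K_t$ minor and with $z$ terminals is equivalent, as far as small minors are concerned, to a graph of size $O(z)$. This is the earlier result closest to our main step. It gives no control over the way the small graph changes when one more terminal is added. We show in Theorem~\ref{thm:online} that $z$ terminals, arriving one at a time, can be accommodated with $O(z)$ changes in total.

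To do so we grow a system of disjoint trees, each of which is a single vertex or is close to only boundedly many others. If many disjoint paths lead far away from one of the trees, then together with $\rho$ of the trees they contain a wall of size $\Omega(\rho)$. Here we use the work of Kawarabayashi, Thomas and Wollan~\cite{KTW}. Their Flat Wall Theorem loses only a constant factor in the size of the wall, and their proof finds a good subwall by producing more disjoint candidates than there are obstacles. In our situation there are $\Omega(\rho^2)$ disjoint flat subwalls and only $O(\rho)$ neighboring trees. So some flat subwall involves none of the latter, and it contains an edge that can be deleted for a reason that is visible locally. When no such edge is left, every tree is surrounded by a small cut. Since the construction is local, a new terminal disturbs only a small part of it.

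Several other ideas are borrowed. The deletion of irrelevant parts of a flat wall is due to Robertson and Seymour~\cite{RS13,RS22}, and it was extended to subdivisions in~\cite{GKMW}. Lemma~\ref{lem:patch} is a version of this rule, and its proof follows the use of annuli in~\cite{BST,GSTcomb,GSThit}. Splitting a dynamic graph along separators and replacing the parts by small graphs goes back to~\cite{GIS,EGIS}. Chains of such replacements with periodic rebuilding appear, for instance, in~\cite{CGHPS,KNPS}.

Section~\ref{sec:equiv} defines the equivalence we use. Section~\ref{sec:wall} finds edges that can be deleted, and Section~\ref{sec:trees} constructs the trees. These are combined in Section~\ref{sec:online}. Theorems~\ref{thm:query} and~\ref{thm:main} are proved in Section~\ref{sec:proof}.

\section{Equivalent graphs}\label{sec:equiv}

Recall that if $H$ has no isolated vertices, then there is a finite list of graphs without isolated vertices such that a graph has an $H$ minor if and only if it contains a subdivision of a graph on the list. We fix $t$ and $\delta$ as in Theorem~\ref{thm:query}. By increasing $\delta$ we may assume that the graphs on the list for $K_t$ have at most $\delta$ edges. Constants, including those implicit in the $O$ notation and in the words ``polynomial time'', may depend on $t$ and $\delta$.

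We use without further mention the theorem of~\cite{RS13} that, for fixed $k$, disjoint paths joining $k$ given pairs of vertices can be found in polynomial time if they exist. By trying all choices of the branch vertices and their neighbors, we can therefore find a subdivision of any fixed graph in polynomial time, with any of its branch vertices prescribed.

\begin{Definition}
Let $G,G'$ be graphs and let $B$ be a set of vertices. We write $G\equiv_BG'$ if for every graph $F$ with $V(F)\cap V(G\cup G')\subseteq B$, the graphs $F\cup G$ and $F\cup G'$ realize the same $\delta$-queries with roots in $V(F)$.
\end{Definition}

This is an equivalence relation. It ignores isolated vertices, and it preserves the absence of a $K_t$ minor. The following is immediate from the definition.

\begin{Lemma}\label{lem:glue}
Let $G\equiv_BG'$ and $V(F)\cap V(G\cup G')\subseteq B$. Then $F\cup G\equiv_{B'}F\cup G'$ for every $B'\subseteq B\cup V(F)$.
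\end{Lemma}

The \emph{folio} of $(G,B)$ consists of the graphs $\Sigma$, taken up to isomorphisms that fix $B$ pointwise, with the following properties: $B\subseteq V(\Sigma)$, the graph $\Sigma$ has at most $\delta+|B|$ edges and no isolated vertex outside $B$, and $G$ contains a subdivision of $\Sigma$ in which each vertex of $B$ corresponds to itself. Vertices of $B\setminus V(G)$ are regarded here as isolated vertices of $G$.

\begin{Lemma}\label{lem:folio}
If $(G,B)$ and $(G',B)$ have the same folio, then $G\equiv_BG'$.
\end{Lemma}

\begin{proof}
Take a subdivision in $F\cup G$ that realizes a query, and declare its vertices in $B$ to be branch vertices as well. It now consists of at most $\delta+|B|$ paths, each contained in $F$ or in $G$. The paths not contained in $F$, together with $B$, form a subdivision of a member of the folio of $(G,B)$. Replace it by the corresponding subdivision in $G'$. The converse is symmetric.
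\end{proof}

Suppose that $|B|$ is bounded and that no edge of $G$ has both ends in $B$. A \emph{gadget} for $(G,B)$ is a smallest graph $G'$ that has no such edge either, and for which $(G',B)$ has the same folio as $(G,B)$. There are finitely many folios, so gadgets have bounded size. A gadget can be found in polynomial time by computing the folio and then searching exhaustively. Its vertices outside $B$ will always be new vertices.

\begin{Definition}
For $Y\subseteq V(G)$ let $G\at Y$ be the subgraph formed by $Y$ and all edges with an end in $Y$, and let $N_G(Y)=V(G\at Y)\setminus Y$. A set $E\subseteq E(G[Y])$ is \emph{$Y$-redundant} in $G$ if $G\at Y\equiv_BG\at Y-E$, where $B=V(G)\setminus Y$.
\end{Definition}

This property depends only on $Y$ and $G\at Y$. By Lemma~\ref{lem:glue}, a $Y$-redundant set is $U$-redundant for every $U\supseteq Y$. If $E$ is $U$-redundant in $G$ and $E'$ is $U$-redundant in $G-E$, then $E\cup E'$ is $U$-redundant in $G$.

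We close this section with two well-known facts about sparsity.

\begin{Lemma}\label{lem:sparse}
There is an integer $d\ge1$ such that every graph $G$ with no $K_t$ minor satisfies the following.
\begin{enumerate}
\item[\rm(a)] $|E(G)|\le d|V(G)|$.
\item[\rm(b)] If $\Lambda\subseteq V(G)$ and $C$ ranges over a family of disjoint connected subgraphs of $G-\Lambda$, then $N_G(V(C))\cap\Lambda$ takes at most $d(|\Lambda|+1)$ values.
\end{enumerate}
\end{Lemma}

\begin{proof}
By a theorem of Mader~\cite{Mad}, (a) holds with some integer $d_0$. For (b) start with the edgeless graph on $\Lambda$ and go through the family. If $C$ has two neighbors in $\Lambda$ that are not yet adjacent, join one such pair. The result is a minor of $G$, so this happens at most $d_0|\Lambda|$ times. For every other $C$ the set in question is a clique of the result. That graph is $2d_0$-degenerate, and hence has at most $4^{d_0}|\Lambda|+1$ cliques.
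\end{proof}

\section{Redundant edges in flat walls}\label{sec:wall}

In this section we show that a subgraph of tree-width linear in $m$ gives rise to $m^2$ disjoint sets $Y$, each containing a $Y$-redundant edge. We use the terminology of~\cite{KTW} for walls. Thus an $r$-wall has $r$ disjoint horizontal paths and $r$ disjoint vertical paths, and the first and last of each kind form the outer cycle and meet at the four corners.

A \emph{bramble} is a family of connected subgraphs, any two of which intersect or are joined by an edge. If no set of fewer than $k$ vertices meets all members of a bramble, then the graph has tree-width at least $k-1$~\cite{ST}. We need four further results. The first is due to Demaine and Hajiaghayi~\cite{DH}.

\begin{Theorem}\label{thm:dh}
There is a constant $c_0$ such that, for every $r\ge2$, every graph with no $K_t$ minor and of tree-width at least $c_0r$ contains an $r$-wall.
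\end{Theorem}

The second is the Flat Wall Theorem. For $N\subseteq V(K)$, the \emph{torso} of $K$ on $N$ is the graph with vertex-set $N$ in which two vertices are adjacent if $K$ has a path between them with no internal vertex in $N$. Put $a=12288t^{24}$.

\begin{Theorem}\label{thm:fw}
Let $r\ge3$, let $G$ have no $K_t$ minor, and let $W$ be an $R$-wall in $G$, where $R=49152t^{24}(60t^2+r)$. In polynomial time one can find a set $A\subseteq V(G)$ with $|A|\le a$, an $r$-subwall $W'$ of $W$ with outer cycle $D$, a graph $K$ with $W'\subseteq K\subseteq G-A$, and a set $N\subseteq V(K)$ such that
\begin{enumerate}
\item[\rm(a)] every edge of $G-A$ with an end in $V(K)\setminus V(D)$ belongs to $K$,
\item[\rm(b)] the corners of $W'$ belong to $N$, and
\item[\rm(c)] each component of $K-N$ has at most three neighbors in $K$, and the torso of $K$ on $N$ is planar.
\end{enumerate}
\end{Theorem}

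This is contained in~\cite[Theorem~7.7]{KTW}: take for $K$ the side of the separation that contains the wall, and for $N$ the set of nodes of the rendition. We do not use the assertions of~\cite{KTW} about the remaining pegs or about subwalls of flat walls, which were amended in~\cite{Arn}. We call the vertices in $N$ \emph{nodes} and the components of $K-N$ \emph{flaps}. The neighbors of a flap are understood to be its neighbors in $K$; they are pairwise adjacent in the torso.

A \emph{linkage} is a union of disjoint paths, each with at least one edge. A \emph{rerouting} of it is a linkage whose paths join the same pairs of vertices. Disjoint cycles $C_1,\dots,C_h$ in the plane are \emph{nested} if each lies inside the previous one. A \emph{rail} is a path from $C_1$ to $C_h$ whose intersection with each $C_i$ is a path. The third result is due to Robertson and Seymour~\cite{RS22}, and the fourth to Golovach, Stamoulis and Thilikos~\cite{GSTcomb}.

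\begin{Theorem}\label{thm:irr}
For every $k$ the following holds for all sufficiently large $g$. Let $G=\Gamma\cup G_1$, where $\Gamma$ is a plane graph with nested cycles $C_1,\dots,C_g$, drawn in the disk bounded by $C_1$, and $V(\Gamma\cap G_1)\subseteq V(C_1)$. Let $v$ be a vertex of $\Gamma$ strictly inside $C_g$. Then every linkage in $G$ with at most $k$ paths and no end in $\Gamma$ has a rerouting that avoids $v$.
\end{Theorem}

\begin{Theorem}\label{thm:comb}
For every $k$ the following holds for all sufficiently large $g$. Let $G=\Gamma\cup G_1\cup G_2$, where $\Gamma$ is a plane graph with nested cycles $C_1,\dots,C_{2g+1}$ and $g$ disjoint rails, drawn in the annulus bounded by $C_1$ and $C_{2g+1}$. Assume that $G_1,G_2$ are disjoint, $V(\Gamma\cap G_1)\subseteq V(C_1)$ and $V(\Gamma\cap G_2)\subseteq V(C_{2g+1})$. Then every linkage in $G$ with at most $k$ paths and no end in $\Gamma$ has a rerouting whose intersection with $C_{g+1}$ is contained in the rails.
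\end{Theorem}

We apply Theorem~\ref{thm:comb} in the following form. If there are $2g$ nested cycles instead, then the rerouting can be chosen so that each of its edges from $C_g$ to a vertex strictly inside $C_g$ lies on a rail. To see this, add a new cycle that runs just inside $C_g$, subdividing the edges that it crosses, and apply the theorem. Each rail meets the new cycle in exactly one vertex, so the rerouting uses none of its edges and crosses it only along rails.

\begin{Lemma}\label{lem:patch}
There is a constant $w$ with the following property. Let $G,A,D,K,N$ be as in Theorem~\ref{thm:fw}, and let $\Gamma$ be the torso, drawn in the sphere. Let $\Delta$ be a closed disk containing no node of $D$, and let $W_0$ be a $w$-wall in $\Gamma$, drawn in $\Delta$ with its outer cycle $O$ as the boundary. Let $I$ be the vertex-set of the component of $\Gamma-V(O)$ that contains $W_0-V(O)$, and let $Y$ consist of $I$ and the vertices of all flaps with a neighbor in $I$. Then $G[Y]$ is connected, $N_G(Y)\subseteq V(O)\cup A$, and in polynomial time one can find a cycle $C$ in $G[Y]$ such that $\{e\}$ is $Y$-redundant for every $e\in E(C)$.
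\end{Lemma}

\begin{proof}
Every edge of $\Gamma[I]$ corresponds to a path in $G[Y]$, so $G[Y]$ is connected. A flap that meets $D$ has a neighbor on $D$, and hence has no neighbor in $I$. Thus $Y\cap V(D)=\emptyset$, and Theorem~\ref{thm:fw}(a) implies that $N_G(Y)\subseteq V(O)\cup A$. From now on we disregard the nodes outside $I\cup V(O)$, and we regard $\Delta$ as a disk in the plane.

We first explain how to apply the two rerouting theorems. Let $\Theta\subseteq\Delta$ be a closed disk or annulus bounded by cycles of $\Gamma[I]$. Its \emph{zone} consists of the nodes in $\Theta$ and the vertices of the flaps adjacent to them. A vertex belongs to the zones of at most three pairwise disjoint such sets. Let $G^\circ$ be a graph that contains the subgraph of $G$ induced by the zone, and in which every edge with an end in $Y$ is an edge of $G-A$. Form $\widehat G$ from $G^\circ$ by deleting each flap of the zone and making its neighbors in $G^\circ$ pairwise adjacent.

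\claim{1}{A linkage in $G^\circ$ with no end in the zone yields a linkage in $\widehat G$ joining the same pairs, and every linkage in $\widehat G$ lifts to a linkage in $G^\circ$ joining the same pairs.}

In one direction replace each passage through a deleted flap by an edge. In the other replace each new edge by a path through a flap. No flap is used by two different paths, because it has at most three neighbors. We obtain disjoint walks, and these contain the required paths. This proves~(1).

\medskip
The edges of $\widehat G$ at nodes in $\Theta$ are edges of $\Gamma$. Moreover, no flap has neighbors on both sides of a cycle of $\Gamma$. Hence $\widehat G$ has the form required by Theorem~\ref{thm:irr} or~\ref{thm:comb}, with $\Gamma\cap\Theta$ as the plane part.

Let $M$ be a subdivision of a graph with $k$ edges, contained in some graph. Let $T$ consist of $A$ and the branch vertices of $M$. Call a vertex \emph{special} for $M$ if it belongs to $T$ or is adjacent in $M$ to a vertex of $T$. The components of $M-T$ are at most $k+a$ paths with special ends. Let $L$ be the linkage formed by those with an edge, and let $G^\circ$ be obtained from the ambient graph by deleting $T$ and the one-vertex components. Replacing $L$ by a rerouting in $G^\circ$ turns $M$ into a subdivision with the same branch vertices. Its edges outside the rerouting have both ends special. Thus, by~(1), we can reroute $M$ using any $\Theta$ whose zone contains no special vertex.

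A subdivision realizing a $\delta$-query has at most $s=4\delta+3a$ special vertices. Take $g$ as in Theorem~\ref{thm:comb} for $k=\delta+a$. If $w$ is large, then $W_0-V(O)$ provides disjoint concentric annuli $\Theta_1,\dots,\Theta_{3s+1}$, each with $2g$ nested cycles and $g$ disjoint rails, that surround a subwall as large as we please. For each $j$ let $O_j$ be the $g$th cycle of $\Theta_j$. Let $S_j$ be the set of ends of the $g$ rail edges that lead from $O_j$ to its inside, and put $B_j=S_j\cup A$. Let $U_j$ consist of the nodes strictly inside $O_j$ and the vertices of the flaps that have more than half of their neighbors strictly inside $O_j$. Let $G_j$ be the graph formed by $B_j$ and the edges of $G$ with one end in $U_j\setminus S_j$ and the other in $U_j\cup B_j$.

\claim{2}{Let $F$ be a graph disjoint from $Y$, and let $G^*=F\cup G\at Y$. If $G^*$ realizes a $\delta$-query, then so does $G_j\cup(G^*-(U_j\setminus S_j))$ for some $j$.}

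Let $M$ realize the query, and choose $j$ so that the zone of $\Theta_j$ contains no special vertex. Reroute $M$ by the second form of Theorem~\ref{thm:comb}. Let $\widehat L$ be the rerouting in $\widehat G$, and let $M'$ be the resulting subdivision. It suffices to show that every edge $uv$ of $M'$ with $u\in U_j$ and $v\notin U_j\cup A$ has an end in $S_j$.

The vertex $v$ lies on $O_j$ or in a flap adjacent to $O_j$. So it is not special, and $uv$ belongs to the lift of $\widehat L$. If $u$ and $v$ are nodes, then $uv$ is an edge of $\widehat L$ from $O_j$ to its inside, and so lies on a rail. If $v$ is in a flap, then $uv$ arises from an edge $uy$ of $\widehat L$. That flap is not in $U_j$, so $y$ is not strictly inside $O_j$. Hence $uy$ lies on a rail and $u\in S_j$. If $u$ is in a flap, then $uv$ arises from an edge $vy$ of $\widehat L$. That flap is in $U_j$, so $y$ is strictly inside $O_j$, and $v\in S_j$. This proves~(2).

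\claim{3}{There is a cycle $C$ in $G[Y]$ such that, for every $j$, we have $V(C)\subseteq U_j\setminus S_j$, and $(G_j-E(C),B_j)$ has the same folio as $(G_j,B_j)$.}

For each $j$ and each member of the folio of $(G_j,B_j)$ choose a subdivision of it in $G_j$. The number of these subdivisions, and the numbers of their paths and special vertices, are bounded independently of $w$. Hence, if $w$ is large, the subwall surrounded by the annuli provides a disk $\Theta$ whose zone contains none of their special vertices, with a brick $C_0$ surrounded in $\Theta$ by as many nested cycles as Theorem~\ref{thm:irr} requires for them. The zone is contained in every $U_j\setminus S_j$. By applying that theorem repeatedly, deleting one vertex of $C_0$ at a time, we reroute each chosen subdivision within its graph $G_j$ so that it avoids $V(C_0)$. It then also avoids every flap with two neighbors on $C_0$, because such a flap contains no special vertex and has at most one other neighbor.

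Assign a flap to each edge of $C_0$ that is not an edge of $G$. Since $C_0$ has length at least six, a flap is assigned to at most two edges, and these are consecutive. Replace each such edge or pair of edges by a path through its flap. The result is a cycle $C$ of $G$ that all the rerouted subdivisions avoid. This proves~(3).

\medskip
Let $e\in E(C)$. By~(3) and Lemma~\ref{lem:folio} we have $G_j\equiv_{B_j}G_j-e$ for all $j$. The two graphs whose union appears in~(2) meet only in $B_j$. Hence every $\delta$-query with roots in $V(F)$ that is realized by $G^*$ is realized by $G^*-e$, and so $\{e\}$ is $Y$-redundant. Finding $C$ requires only the subdivisions chosen in~(3), and thus takes polynomial time.
\end{proof}

\begin{Lemma}\label{lem:many}
There is an integer $c_1$ such that the following holds for every fixed integer $m\ge1$. Given a graph $G$ with no $K_t$ minor and a subgraph $J$ of tree-width at least $c_1m$, one can find in polynomial time a set $A$ of at most $a$ vertices and disjoint sets $Y_1,\dots,Y_{m^2}\subseteq V(G)$ such that, for every $i$,
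\begin{enumerate}
\item[\rm(a)] $G[Y_i]$ is connected and meets $J$, and $N_G(Y_i)\subseteq V(J)\cup A$, and
\item[\rm(b)] $G[Y_i]$ has a cycle, also found by the algorithm, such that $\{e\}$ is $Y_i$-redundant for each of its edges $e$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $r$ be a sufficiently large constant multiple of $m$. If $c_1$ is large, then by Theorem~\ref{thm:dh} we may apply Theorem~\ref{thm:fw} to a wall in $J$. Let $A,W',D,K,N$ be the outcome, and draw the torso $\Gamma$ in the sphere. The nodes of any connected subgraph of $K$ induce a connected or null subgraph of $\Gamma$.

For $1<i,j<r$ let $T_{ij}$ be the union of the $i$th horizontal and $j$th vertical paths of $W'$, with their four ends deleted. There are disjoint subpaths of $D$ from these four ends to the four corners. If $T_{ij}$ lay in a flap, each of these subpaths would contain a neighbor of that flap, which is impossible. So $T_{ij}$ contains a node. The union of any two of the graphs $T_{ij}$ is connected, and therefore their sets of nodes form a bramble in $\Gamma_0=\Gamma[N\cap V(W')\setminus V(D)]$. Every set of fewer than $r-2$ vertices misses some $T_{ij}$. Thus $\Gamma_0$ has tree-width at least $r-3$.

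By Theorem~\ref{thm:dh} for planar graphs, $\Gamma_0$ has a wall that contains $m^2+1$ disjoint $w$-subwalls, each formed by consecutive horizontal and vertical paths. A wall has a unique drawing in the sphere, so these subwalls occupy disjoint closed disks bounded by their outer cycles. The nodes of $D$ induce a connected subgraph of $\Gamma$ disjoint from $\Gamma_0$, and hence at most one of the disks contains any of them. Apply Lemma~\ref{lem:patch} to $m^2$ other disks. The resulting sets are disjoint, because no flap has neighbors in the interiors of two of the disks. Since $V(\Gamma_0)\subseteq V(J)$, they satisfy (a) and~(b).
\end{proof}

\section{Disjoint trees with few neighbors}\label{sec:trees}

In this section and the next, $P$ is a graph with no $K_t$ minor whose vertices are declared to be \emph{terminals} one at a time. With $d$ as in Lemma~\ref{lem:sparse}, put
\[
\lambda=2d,\qquad d'=2d(1+\lambda^2),\qquad\kappa=16\lambda d',\qquad\theta=\lambda\kappa .
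\]

\begin{Definition}
A \emph{skeleton} is a set $\cX$ of disjoint trees in $P$, each of maximum degree at most $\lambda$. A member with one vertex is a \emph{pin}, and any other member is a \emph{strand}. A \emph{pocket} is a component of the graph obtained from $P$ by deleting the vertices of all members. Two distinct members \emph{see} each other if they are adjacent in $P$ or are adjacent to a common pocket. The skeleton is \emph{stable} if every pocket is adjacent to fewer than $\lambda$ members and every strand sees at most $\theta$ members.
\end{Definition}

No restriction is placed on what a pin sees. To \emph{split} a strand $X$ at $x\in V(X)$ is to replace it by the pin $x$ and the components of $X-x$. This increases the number of members by at least one and at most~$\lambda$.

\begin{Lemma}\label{lem:skel}
Starting from the empty skeleton, and spending polynomial time per terminal, one can maintain a stable skeleton in which every terminal is a pin. The only operations used are splitting a strand and adding a tree contained in a pocket. At most $8\lambda z$ members are created while the first $z$ terminals are processed.
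\end{Lemma}

\begin{proof}
If a new terminal lies in a pocket, we add it as a pin. If it lies in a strand, we split the strand there. Then we apply the following rules for as long as possible, giving priority to the first.
\begin{enumerate}
\item[(R1)] Suppose that a pocket is adjacent to at least $\lambda$ members. Choose $\lambda$ of them, and add a minimal tree in the pocket that contains a neighbor of each. This tree has at most $\lambda$ leaves, and so has maximum degree at most $\lambda$.
\item[(R2)] Suppose that a strand $X$ sees more than $\theta$ members. Choose $\kappa$ paths, called \emph{arms}, from $X$ to $\kappa$ distinct other members, such that each is an edge or has its interior in a pocket, and no pocket is used twice. This can be done greedily, because (R1) does not apply. Split $X$ at a vertex $x$ such that at most $\kappa/2$ arms start in each component of $X-x$.
\end{enumerate}
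Each rule increases the number of members, so we reach a stable skeleton in polynomial time. Consider the stable skeleton after $z\ge1$ terminals. Let it have $p$ members, and let $\alpha$ and $\beta$ be the total numbers of applications of (R1) and (R2) so far. Then $p\le\lambda z+\alpha+\lambda\beta$.

\claim{1}{$\alpha\le p/2$.}

The number of adjacent pairs of members never decreases, and (R1) increases it by at least $\lambda$. It is at most $dp$ by Lemma~\ref{lem:sparse}(a), applied after contracting the members. This proves~(1).

\claim{2}{At most $d'p$ ordered pairs of members see each other.}

At most $2dp$ ordered pairs are adjacent. By Lemma~\ref{lem:sparse}(b), again after contracting the members, the set of members adjacent to a pocket takes at most $2dp$ values. Each value accounts for fewer than $\lambda^2$ pairs. This proves~(2).

\claim{3}{$\lambda\beta\le p/4$.}

The vertex-sets of the $\beta$ strands split by (R2) form a rooted forest under inclusion. At least $\beta/2$ of them have at most one child. For such a set $X$, let $X^*$ be $X$ with its child, if any, removed. The sets $X^*$ are pairwise disjoint, and each is a union of current members. By the choice of $x$, at least $\kappa/2$ of the arms chosen for $X$ start in $X^*$.

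Follow such an arm from its start to the next vertex that belongs to a current member. That member is seen by the current member containing the start. It is contained either in the pocket used by the arm or in the member at which the arm ended, both taken at the time when $X$ was split. Hence different arms of $X$ lead to different current members. We have found at least $\beta\kappa/4$ distinct ordered pairs that see each other, and (3) follows from~(2).

\medskip
By (1) and (3) we have $p\le4\lambda z$. Each split replaces one member by at least two, so at most $2p$ members have been created.
\end{proof}

\begin{Definition}
The \emph{cells} of a stable skeleton are its strands and pockets. Two cells are adjacent if an edge of $P$ joins them. The \emph{distance} between two vertices that are not pins is the distance between their cells in the resulting graph. The \emph{ball} of radius $j$ around a cell is the set of vertices at distance at most $j$ from it.
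\end{Definition}

Balls contain no pins. No two pockets are adjacent, so stability has the following consequence.

\begin{Lemma}\label{lem:ball}
The number of strands in a ball of radius $j$, and the number of pins with a neighbor in it, are bounded by a function of $j$ and $t$.
\end{Lemma}

\section{Adding terminals one at a time}\label{sec:online}

We now use Lemma~\ref{lem:many} to surround every strand by a small cut. Choose an integer $m$ so that $\rho=c_1m+1$ satisfies
\[
m^2>\theta(\rho+a).
\]
This is where we need the bound in Theorem~\ref{thm:fw} to be linear in $r$. Put $\ell=4\rho+2a$. Let $\chi$ be an upper bound on the number of strands in a ball of radius $2\ell$, and put $\mu=\rho2^\chi$.

\begin{Lemma}\label{lem:cut}
Let $X$ be a strand of a stable skeleton, let $U$ be the ball of radius $\ell$ around $X$, and let $G$ be a spanning subgraph of $P$ that contains all strands. In polynomial time one can find sets $E_X\subseteq E(G[U])$ and $S_X\subseteq U$ such that
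\begin{enumerate}
\item[\rm(a)] $E_X$ is $U$-redundant in $G$ and contains no edge of a strand, and
\item[\rm(b)] $|S_X|<\mu$, and $S_X$ meets every path in $G[U]-E_X$ from $X$ to a vertex at distance $2\rho$ from~$X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $G[U]$ does not have $\mu$ disjoint paths from $X$ to vertices at distance $2\rho$, then Menger's theorem gives $S_X$, and we take $E_X=\emptyset$. So assume that it has. We will find an edge $e$ in no strand such that $\{e\}$ is $U$-redundant. The lemma follows by deleting $e$ and repeating.

For $j=0,2,\dots,2\rho-2$, each of the paths has an edge from distance $j$ to distance $j+1$, and one end of that edge is in a strand. Thus each path meets at least $\rho$ strands before it first reaches distance $2\rho$. Replace it by its shortest initial segment that meets $\rho$ strands. There are at most $2^\chi$ possibilities for the set of these strands, so some $\rho$ of the segments meet the same $\rho$ strands. Let $J$ be the union of those segments and strands. The unions of one segment and one strand form a bramble, and hence $J$ has tree-width at least $\rho-1=c_1m$. Let $A$ and $Y_1,\dots,Y_{m^2}$ be given by Lemma~\ref{lem:many}. Let $\cT$ be the set of strands that meet $V(J)\cup A$. Then $|\cT|\le\rho+a$.

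\claim{1}{Some $Y_i$ meets no member of the skeleton outside $\cT$.}

Every vertex of $J$ lies in a strand of $\cT$ or in a pocket adjacent to one. Suppose that $Y_i$ meets a member outside $\cT$, and take a shortest path in $G[Y_i]$ from $J$ to such a member, say $X'$. Then $X'$ is seen by a strand of $\cT$. Moreover, $V(X')\subseteq Y_i$. This is clear if $X'$ is a pin, and otherwise it holds because $X'$ is a connected subgraph of $G$ that avoids $V(J)\cup A\supseteq N_G(Y_i)$. The strands of $\cT$ see at most $\theta(\rho+a)<m^2$ members, and the sets $Y_i$ are disjoint. This proves~(1).

\medskip
Let $Y_i$ be as in (1). It induces a connected graph, contains no pin, and meets at most $\rho+a$ strands. So any two of its vertices are at distance at most $2(\rho+a)$. It also meets $J$, which lies within distance $2\rho$ of $X$. Hence $Y_i\subseteq U$. The strands form a forest, so the cycle in Lemma~\ref{lem:many}(b) has an edge $e$ that lies in no strand. This edge is as required.
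\end{proof}

Whether a pair $(E_X,S_X)$ satisfies (a) and (b) depends only on the cells in $U$ and on $G\at U$. This is the locality that the next proof uses.

\begin{Theorem}\label{thm:online}
There is a deterministic algorithm that performs the following task.\\
{\bf Input:} A graph $P$ with no $K_t$ minor, followed by terminals presented one at a time.\\
{\bf Output:} Initially and after each terminal, a graph $R$ with $R\equiv_BP-E(P[B])$, where $B$ is the current set of terminals. No edge of $R$ has both ends in $B$. The total number of edges inserted into or deleted from $R$ so far, including its initial edges, is $O(|B|+1)$.\\
{\bf Running time:} Polynomial in $|V(P)|$, initially and for each terminal.
\end{Theorem}

\begin{proof}
We maintain the skeleton of Lemma~\ref{lem:skel}, and a coloring of its strands by $1,\dots,\chi$ in which distinct strands at distance at most $2\ell$ have different colors. For each strand $X$ we maintain a pair $(E_X,S_X)$. Let $P_i$ be obtained from $P$ by deleting the sets $E_X$ for all strands of color less than $i$. We require that the pair of each strand of color $i$ satisfy Lemma~\ref{lem:cut} with $G=P_i$. Put $P^-=P_{\chi+1}$, and let $S$ consist of the pins and the vertices of all the sets $S_X$.

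\claim{1}{Any two vertices in the same component of $P^--S$ are at distance at most $4\rho$, and each component has boundedly many neighbors in $P^-$.}

A component that meets a strand $X$ lies within distance $2\rho$ of $X$, by Lemma~\ref{lem:cut}(b). Any other component lies in a pocket. So every component lies in a ball of radius $2\rho$. Each of its neighbors is a pin adjacent to that ball, or belongs to $S_{X'}$ for a strand $X'$ within distance $2\rho+1+\ell$ of the center of the ball. Now (1) follows from Lemma~\ref{lem:ball}.

\medskip
We group the components of $P^--S$ according to their sets of neighbors in $P^-$. If $T$ is such a set, let $V_T$ be the set of vertices of the components in its group. Let $R$ consist of the edges of $P^-[S]$ that do not have both ends in $B$, together with a gadget for $(P^-\at{V_T},T)$ for each $T$.

\claim{2}{$R\equiv_BP-E(P[B])$.}

Start with $P-E(P[B])$ and delete the sets $E_X$ in order of color. The balls of radius $\ell$ contain no terminal, and those around strands of the same color are disjoint. Hence $E_X$ is still redundant for its ball when it is deleted. Then replace each $P^-\at{V_T}$ by its gadget. Every step preserves $\equiv_B$, by Lemmas~\ref{lem:glue} and~\ref{lem:folio}. This proves~(2).

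\medskip
Initially the skeleton is empty and $R$ is a single gadget. Suppose now that a terminal arrives, and that the next stable skeleton has $k$ new members. Each new member is contained in an old cell. Let $\Omega_j$ be the set of vertices at old distance at most $j$ from a vertex of a new member. This is a union of at most $k$ old balls. Every cell of the new skeleton is contained in an old cell, so distances do not decrease. Every old cell disjoint from $\Omega_0$ is still a cell.

The surviving strands keep their colors, and the new ones are colored greedily. We discard the pairs of the strands that were split. Then, for $i=1,\dots,\chi$ in turn, we use Lemma~\ref{lem:cut} to compute a new pair for each strand of color $i$ contained in $\Omega_{2\ell i}$. This includes all new strands. The other pairs are kept.

\claim{3}{The pairs that are kept still satisfy Lemma~\ref{lem:cut}.}

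Let $X$ be a strand of color $i$ whose pair is kept, and let $U$ be its old ball of radius $\ell$. Then $U$ is disjoint from $\Omega_{2\ell i-\ell}$. In particular, the cells in $U$ are unchanged, and $U$ is also the new ball of radius $\ell$ around $X$. The sets $E_{X'}$ of color less than $i$ that were discarded or newly computed have all their ends in $\Omega_{2\ell(i-1)+\ell}$. Thus $P_i\at U$ is unchanged. This proves~(3).

\claim{4}{Only $O(k)$ gadgets and $O(k)$ edges of $P^-[S]$ have to be changed.}

Put $j=2\ell\chi+\ell$. The vertices that enter or leave $S$, and the ends of the edges that enter or leave $P^-$, all belong to $\Omega_j$. Let $\Omega=\Omega_{j+1+4\rho}$, and let $\Lambda$ be the set of vertices in $\Omega\cup N_P(\Omega)$ that belong to the old or the new $S$. Such a vertex is an old pin adjacent to $\Omega$, or a new pin, or it belongs to an old or new set $S_X$, where $X$ is a new strand or an old strand within distance $\ell+1$ of $\Omega$. Hence $|\Lambda|=O(k)$ by Lemma~\ref{lem:ball}.

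An edge that enters or leaves $P^-[S]$ has both ends in $\Lambda$, and there are $O(k)$ such edges by Lemma~\ref{lem:sparse}(a). Next, consider a component of the old or the new graph $P^--S$. If it avoids $\Omega_{j+1}$, then it is a component of both, with the same incident edges. Otherwise it is contained in $\Omega$, by~(1) and because old distances are at most new distances. Its neighbors then belong to $\Lambda$. By Lemma~\ref{lem:sparse}(b), applied once to the old and once to the new graph, the components of the latter kind have $O(k)$ distinct sets of neighbors. For every other set $T$ the graph $P^-\at{V_T}$ is unchanged, and we keep its gadget. This proves~(4).

\medskip
By Lemma~\ref{lem:skel} the numbers $k$ add up to $O(|B|)$. The only changes of $R$ not counted in~(4) are deletions of edges whose ends have both become terminals, and there are at most $d|B|$ of those. Every step takes polynomial time.
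\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

The algorithm of Theorem~\ref{thm:online} makes few changes but is slow, so we run it on small graphs only. These are supplied by the following form of the divisions of Frederickson~\cite{Fre}.

\begin{Lemma}\label{lem:div}
Let $\sigma$ be a sufficiently large integer, and let $G$ be a graph on $n$ vertices with no $K_t$ minor. In time $O(n\log n)$ one can write $G$ as a union of edge-disjoint subgraphs, called \emph{pieces}, each with at most $\sigma^3$ vertices, such that
\[
\sum_P\big(|V(P)\cap B|+1\big)=O(n/\sigma+1),
\]
where the sum is over the pieces and $B$ is the set of vertices that lie in more than one piece.
\end{Lemma}

\begin{proof}
Reed and Wood~\cite{RW} give a linear-time algorithm that finds a separation $(V_1,V_2)$ of $G$ of order at most $c_2n^{2/3}$ with $|V_1\setminus V_2|,|V_2\setminus V_1|\le2n/3$, where $c_2$ is a constant. Apply it recursively while there are more than $\sigma^3$ vertices, assigning each edge to one side.

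We may assume that $n>\sigma^3$. Then every piece has at least $\sigma^3/3$ vertices. Since $|V_1|^{2/3}+|V_2|^{2/3}\ge1.2n^{2/3}$, induction shows that for $\sigma\ge20c_2$ and all $n\ge\sigma^3/3$,
\[
\sum_P|V(P)|-n\le20c_2\big(n/\sigma-n^{2/3}/2\big).
\]
Twice the left side is at least $\sum_P|V(P)\cap B|$, and there are $O(n/\sigma^3)$ pieces. The recursion has $O(\log n)$ levels, each of total size $O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:query}]
We may assume that $n$ is large. Let $\sigma=2^{\lceil\sqrt{\log n}\rceil}$, and let $C\ge1$ be a constant to be chosen below, independently of $n$. Put $m_0=dn$ and $m_{i+1}=Cm_i/\sigma$, and let $L$ be the least index with $m_L<\sigma$. Since $\sigma\ge C^2$, we have $L=O(\sqrt{\log n})$.

We maintain graphs $G_0,G_1,\dots,G_L$ with no $K_t$ minor, where $G_0$ is the input graph and $G_i$ has at most $m_i$ edges. Isolated vertices are ignored. For each operation, level $i$ receives a batch of \emph{requests}. A request is an insertion or deletion of an edge of $G_i$, or a root of the current query. The batch for level $0$ is the operation itself.

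For $i<L$, level $i$ works in \emph{phases}. At the start of a phase we divide $G_i$ by Lemma~\ref{lem:div}. Let $B_i$ consist of the vertices in more than one piece and the roots of the current query, if any. During the phase, the ends of every changed edge and every requested root are added to $B_i$. The pieces themselves are left as they were. For each piece $P$ we run the algorithm of Theorem~\ref{thm:online} with terminals $B_i\cap V(P)$. Let $R_P$ be its output, and define
\[
G_{i+1}=G_i[B_i]\cup\bigcup_PR_P .
\]
If a batch would bring the number of requests in the phase above $m_i/\sigma$, we instead apply the entire batch to $G_i$ and start a new phase. In either case the resulting changes of $G_{i+1}$, together with the roots, form the batch for level $i+1$.

\claim{1}{After each batch, $G_{i+1}\equiv_{B_i}G_i$.}

Every edge changed during the phase has both ends in $B_i$. Hence $G_i$ is the union of $G_i[B_i]$ and the graphs $P-E(P[B_i\cap V(P)])$. These meet only in $B_i$, and so (1) follows from Lemma~\ref{lem:glue}.

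\medskip
In particular, $G_{i+1}$ has no $K_t$ minor. The roots of a query belong to all the sets $B_i$, so the query is realized by $G_0$ if and only if it is realized by $G_L$. We decide the latter in time $\sigma^{O(1)}$.

\claim{2}{A phase of level $i$ produces $O(m_i/\sigma)$ requests for level $i+1$, even if we count the insertion of all edges of $G_{i+1}$ at its start and their deletion at its end. It takes time $(m_i/\sigma)\sigma^{O(1)}$.}

A request adds at most two vertices to $B_i$, and each of them lies in at most one piece. By Lemma~\ref{lem:div} and because $m_i\ge\sigma$, both $|B_i|$ and $\sum_P(|B_i\cap V(P)|+1)$ are $O(m_i/\sigma)$ throughout the phase. By Theorem~\ref{thm:online} the graphs $R_P$ undergo $O(m_i/\sigma)$ changes in total. A change of $G_i[B_i]$ is either a request or the appearance of an edge of a piece whose ends now both lie in $B_i$. There are at most $d|B_i|$ changes of the latter kind. The division takes time $O(m_i\log m_i)$, and each piece and each of its terminals takes time $\sigma^{O(1)}$. This proves~(2).

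\medskip
Let $C$ be the constant in the first assertion of~(2). Then $G_{i+1}$ has at most $m_{i+1}$ edges, as required. Let $u_i$ be the number of requests received by level $i$ during the first $q$ operations. Each completed phase, with the batch that ends it, accounts for more than $m_i/\sigma$ of them. So there are at most $1+u_i\sigma/m_i$ phases, and (2) gives $u_{i+1}\le C(u_i+m_i/\sigma)$. Consequently $u_{i+1}+m_{i+1}\le C(u_i+m_i)$, and
\[
u_i+m_i\le C^L(u_0+m_0)=(n+q)2^{O(\sqrt{\log n})}
\]
for all $i$. By (2) the time spent at level $i$ is $(u_i+m_i)\sigma^{O(1)}$, and summing over the levels gives the stated bound.

Graphs and sets are stored in balanced search trees. We restart the structure from the current graph after every $n$ operations, so that the names of new vertices have $O(\log n)$ bits. Neither affects the bound.
\end{proof}

It remains to remove the assumption that the graph excludes a minor. We do this by postponing insertions, a device from~\cite{EGIS}.

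\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\mathcal C$ contains a graph with a vertex and does not contain all graphs. By~\cite{RS20} it has a finite list of excluded minors. Let $H^+$ denote $H$ with a new vertex adjacent to all others. Then $H$ is a minor of $G$ if and only if $H^+$ is a minor of $G^+$, because deleting any vertex of $H^+$ leaves a graph with a subgraph isomorphic to $H$. So, at the cost of one vertex and $n$ initial insertions, it suffices to decide whether the changing graph $G$ has a minor in a finite non-empty set $\mathcal H$ of graphs without isolated vertices.

Let $t=|V(H)|+1$ for some $H\in\mathcal H$. Choose $\delta$ so that the presence of a minor in $\mathcal H$ can be decided by a fixed finite set of $\delta$-queries. We keep a spanning subgraph $G_0$ of $G$ with no minor in $\mathcal H$ in the structure of Theorem~\ref{thm:query}, and we keep the other edges of $G$ in a set $Q$. An inserted edge is placed in $Q$. A deleted edge is removed from $Q$ or from $G_0$.

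After each update we repeat the following while $Q\ne\emptyset$. Take $e\in Q$ and insert it into $G_0$. The resulting graph has no $K_t$ minor, because deleting an end of $e$ leaves a graph with no $K_{t-1}$ minor. If it has no minor in $\mathcal H$, remove $e$ from $Q$ and continue. Otherwise delete $e$ from $G_0$ again, report that $G$ has a minor in $\mathcal H$, and stop. If $Q$ becomes empty, then $G=G_0$, and we report that $G$ has no such minor.

There is at most one unsuccessful attempt per update, and the number of successful attempts is at most the number of insertions. Thus the first $q$ updates cause $O(n+q)$ operations, and the bound follows from Theorem~\ref{thm:query}.
\end{proof}

\end{document}
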